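\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Kt}{\widetilde K}
\newcommand{\dd}{\mathsf d}
\newcommand{\DD}{\mathsf D}
\newcommand{\bA}{\mathbf A}
\newcommand{\Nloc}{N^{\mathrm{loc}}_\beta}

\begin{document}
\title[Counting Pollicott--Ruelle resonances]{Fractal Weyl bounds and sparse Pollicott--Ruelle resonances for Axiom A flows}
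\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle two conjectures of Jin and Tao on the number of Pollicott--Ruelle resonances in strips. First, we prove the fractal Weyl upper bound for open hyperbolic systems. For Axiom A flows with the strong transversality condition in dimension $n\geq2$, it lowers the known bound $\Ocal(E^{n+1})$ to $\Ocal(E^{n-c})$ or better. Second, we construct such a flow, with closed orbits, for which the conjectured linear lower bound fails in every strip.
\end{abstract}
\maketitle

\section{Introduction}

Let $\varphi^t=e^{tX}$ be a $C^\infty$ Axiom A flow on a closed manifold of dimension $n$, and put $P=-iX$. Assume the strong transversality condition: weak stable and weak unstable manifolds of nonwandering points meet transversally. Then $(P-\lambda)^{-1}:C^\infty\to\mathcal D'$ continues meromorphically from $\Im\lambda\gg1$ to $\CC$, by work of Meddane \cite{Me}. Its poles form the set $\Res(P)$ of Pollicott--Ruelle resonances. We count them with multiplicity:
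\begin{align*}
N_\beta(E)&=\#\Res(P)\cap\{|\lambda|\leq E,\ \Im\lambda>-\beta\},\\
\Nloc(E)&=\#\Res(P)\cap\{|\Re\lambda-E|\leq1,\ \Im\lambda>-\beta\}.
\end{align*}

Jin and Tao \cite[Theorem 1.2]{JT} proved that $N_\beta(E)=\Ocal(E^{n+1})$ for every $\beta$. When there is a closed orbit, they also proved that for each $\sigma<1$ there are $\beta,C$ with
\begin{equation}\label{e:JT}
N_\beta(E)\geq E^\sigma/C-C\quad\text{for all }E>0.
\end{equation}
They conjectured a fractal Weyl upper bound \cite[Conjecture 6.7]{JT}, and they conjectured that \eqref{e:JT} holds with $\sigma=1$ \cite[Remark 6.3]{JT}. We prove the first conjecture and disprove the second.

Let $K$ be a hyperbolic set, $E_0^*$ the annihilator of $E_s\oplus E_u$ over $K$, and $p(x,\xi)=\langle\xi,X(x)\rangle$. The trapped set at energy $\omega$ is
\[
\Kt_\omega=E_0^*\cap p^{-1}(\omega).
\]
Write $\delta$ and $\delta_0$ for the upper box dimensions of $\Kt_1$ and $K$. The bundle $E_s\oplus E_u$ is H\"older continuous \cite[\S19.1]{KH}; let $\vartheta\in(0,1]$ be a H\"older exponent for it.

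\begin{thm}\label{t:axioma}
Let $\varphi^t$ be an Axiom A flow with the strong transversality condition and a closed orbit, and let $K$ be the closure of the union of its closed orbits. For all $\beta,\epsilon>0$,
\[
N_\beta(E)=\Ocal(E^{1+\nu+\epsilon}),\qquad \nu=\min\Big(\frac{\delta-1}2,\ \frac{\delta_0-1}{1+\vartheta}\Big).
\]
Moreover $N_\beta(E)=\Ocal(E^{1+\frac{n-1}{1+\vartheta}})$.
\end{thm}

\begin{thm}\label{t:sparse}
There is a $C^\infty$ Axiom A flow on $S^2\times S^1$ with the strong transversality condition, whose nonwandering set consists of four fixed points and a suspended horseshoe, and a sequence $E_k\to\infty$, such that
\[
\lim_{k\to\infty}\frac{N_\beta(E_k)}{E_k}=0\quad\text{for every }\beta>0.
\]
\end{thm}

Thus the range $\sigma<1$ in \eqref{e:JT} is the exact one. Theorem \ref{t:axioma} follows from a local bound for open hyperbolic systems. Let $\Ncal(Y,\varepsilon)$ be the least number of balls of radius $\varepsilon$ that cover $Y$.

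\begin{thm}\label{t:upper}
Let $(\Ucal,X)$ be an open hyperbolic system of dimension $n$ with trapped set $K\neq\varnothing$. For every $\beta>0$ there is $C$ such that
\begin{equation}\label{e:upper}
\Nloc(E)\leq Ch^{1/2}\Ncal(\Kt_{hE},h^{1/2})\quad\text{for all }E\geq1,\ 0<h\leq1/E.
\end{equation}
In particular, for every $\epsilon>0$:
\begin{itemize}
\item[(1)] $\Nloc(E)=\Ocal(E^{\frac{\delta-1}2+\epsilon})$, and one may take $\epsilon=0$ if $\Kt_1$ has pure dimension, that is, $\Ncal(\Kt_1,\varepsilon)=\Ocal(\varepsilon^{-\delta})$;
\item[(2)] $\Nloc(E)=\Ocal(E^{\frac{\delta_0-1}{1+\vartheta}+\epsilon})$ and $\Nloc(E)=\Ocal(E^{\frac{n-1}{1+\vartheta}})$.
\end{itemize}
\end{thm}

Part (1) is \cite[Conjecture 6.7]{JT}, including its clause on pure dimension, with dimension understood as upper box dimension.

\subsection{Previous works and the method of the proof}
For open hyperbolic systems the known bound was $\Nloc(E)=\Ocal(E^n)$ \cite{JT}. For Anosov flows, Faure--Sj\"ostrand \cite{FS} gave the first polynomial bound. Datchev--Dyatlov--Zworski \cite{DDZ} obtained the exponent $(n-1)/2$ for contact Anosov flows, and it is attained on closed hyperbolic manifolds \cite{DFG}. Faure--Tsujii \cite{FT} obtained $(n-1)/(1+\vartheta)$ for all Anosov flows. Theorem \ref{t:upper} contains these last two upper bounds. Arnoldi--Faure--Weich \cite{AFW} proved a fractal bound for open partially expanding maps. J\'ez\'equel \cite{Je26} recently treated the different problem of counting in discs for Gevrey flows.

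The use of an escape function down to distance $h^{1/2}$ from the trapped set is due to Sj\"ostrand \cite{Sj} and Sj\"ostrand--Zworski \cite{SZ}. Weights of variable order were used for Ruelle resonances in \cite{FRS,FS}. The gain from taking $h<1/E$ is the gain that Faure--Tsujii \cite{FT} found by using anisotropic boxes. Our escape function is built from the distance to $\Kt_\omega$ alone, and one formula serves both near $\Kt_\omega$ and at fiber infinity.

The lower bound \eqref{e:JT} comes from the local trace formula introduced by Jin--Zworski \cite{JZ}. Suspensions with constant roof function have linear growth \cite[\S6.2]{JT}. Our example is a time change of a suspended affine horseshoe. Its determinant factors into symbolic determinants, as in the examples of J\'ez\'equel \cite{Je20}. We compare a symbolic determinant with a holomorphic function that has few zeros, and reach that function by modifying the roof on long words, one Taylor coefficient at a time. Prescribing a determinant order by order is an idea from the inverse spectral problem for nonnegative matrices, see Boyle--Handelman \cite{BH} and Kim--Ormes--Roush \cite{KOR}. Here the shift and the weights are fixed, and only $C^\infty$-small changes of the roof are allowed.

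\subsection{Organization of the paper}
Section \ref{s:prelim} contains the preliminaries, and Section \ref{s:upper} proves Theorem \ref{t:upper}. Section \ref{s:roof}, which is independent of these and has its own notation, contains the symbolic construction. Theorems \ref{t:axioma} and \ref{t:sparse} are proved in Section \ref{s:axioma}. Section \ref{s:further} lists what remains open.

\section{Setup and preliminaries}\label{s:prelim}

\subsection{Open hyperbolic systems and their resonances}\label{s:open}
We follow Dyatlov--Guillarmou \cite{DG}. Let $X$ be a nonvanishing vector field on a compact manifold $\overline\Ucal$ whose boundary, possibly empty, is strictly convex for $X$. One extends $X$ to a closed manifold $\Mcal$ so that an orbit segment with both ends in $\Ucal$ (or in $\overline\Ucal$) stays in that set. Put
\[
\Gamma_\pm=\bigcap_{\pm t\geq0}\varphi^t(\overline\Ucal),\qquad K=\Gamma_+\cap\Gamma_-\subset\Ucal.
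\]
The pair $(\Ucal,X)$ is an open hyperbolic system if $K$ is a hyperbolic set. Let $\Phi^t$ be the lift of $\varphi^t$ to $T^*\Mcal$. We use the following facts.

\begin{itemize}
\item[(F1)] \cite[\S2]{DG} The sets $\varphi^{-t}(\Gamma_+)$ converge uniformly to $K$ as $t\to+\infty$. There is an invariant continuous bundle $E_+^*\subset p^{-1}(0)$ over $\Gamma_+$ on which $\Phi^{-t}$ is bounded uniformly in $t\geq0$.
\item[(F2)] \cite[Theorems 1, 2 and \S4]{DG} The resonances are discrete and have imaginary part bounded above. The generalized resonant states at $\lambda$ form a $P$-invariant subspace of $\mathcal D'(\Ucal)$ on which $P-\lambda$ is nilpotent, and its dimension is the multiplicity. These states are supported in $\Gamma_+$ and have wavefront set in $E_+^*$. If $\Im\lambda>-\beta$ they lie in $H^{-s_0}_{\rm loc}$, where $s_0$ depends only on $\beta$ (see also \cite[\S2.4]{JT}).
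\item[(F3)] \cite[Theorem 4]{DG} The resonances are, with multiplicity, the zeros of the entire continuation of
\[
Z(\lambda)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\#e^{i\lambda T_\gamma}}{T_\gamma|\det(I-\mathcal P_\gamma)|}\Big).
\]
Here $\gamma$ runs over closed orbits, with period $T_\gamma$, primitive period $T^\#_\gamma$ and linearized Poincar\'e map $\mathcal P_\gamma$.
\item[(F4)] \cite[Lemma 3.2]{DG2}, \cite[Propositions 5.10, 5.11]{JT} For an Axiom A flow with the strong transversality condition, $\Res(P)$ is the union, with multiplicity, of the resonances of its basic sets. A fixed point contributes finitely many in each strip. Any other basic set contributes those of an open hyperbolic system that has it as trapped set and agrees with the flow near it.
\end{itemize}

\subsection{Dynamics on the cotangent bundle}
Give $T^*\Mcal$ a Sasaki metric. For $\omega\in[0,1]$ let $\dd(\rho)$ be the distance from $\rho=(x,\xi)$ to $\Kt_\omega$. All constants below are uniform in $\omega$. We have $\dd\asymp|\xi|$ for large $\xi$, and
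\begin{equation}\label{e:distort}
|p-\omega|\leq C\dd,\qquad \dd\circ\Phi^t\leq C\dd\quad(|t|\leq1).
\end{equation}

An orbit in $p^{-1}(\omega)$ that is bounded and stays over $\Ucal$ lies in $\Kt_\omega$. Also, $\Kt_\omega$ is a hyperbolic set for the flow on $p^{-1}(\omega)$, uniformly in $\omega$. Indeed, over $\Kt_\omega$ the bundle $Tp^{-1}(\omega)/\RR H_p$ has the invariant vertical subbundle $E_u^*\oplus E_s^*$, with quotient $T\Mcal/\RR X$, and both are hyperbolic.

\begin{lem}\label{l:growth}
Given $\Upsilon>1$, for every sufficiently large $T$ there are a neighbourhood $U$ of $K$ and $\kappa>0$ such that
\[
x\in U,\quad|p(\rho)-\omega|\leq\kappa\dd(\rho)\quad\Longrightarrow\quad\max_\pm\dd(\Phi^{\pm T}\rho)\geq\Upsilon\dd(\rho).
\]
\end{lem}
\begin{proof}
We first find $S$ and a neighbourhood $U_1$ of $K$ such that
\begin{equation}\label{e:double}
\max_{|t|\leq S}\dd(\Phi^t\rho)\geq2\dd(\rho)\quad\text{for }\rho\in p^{-1}(\omega)\text{ over }U_1.
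\end{equation}
If there were none, we would have $\rho_k\in p^{-1}(\omega_k)$ with $x_k\to K$ and $\dd(\Phi^t\rho_k)<2\dd_k$ for $|t|\leq k$, where $\dd_k=\dd(\rho_k)$. Pass to a subsequence with $\omega_k\to\omega$ and $\dd_k$ convergent in $[0,\infty]$.

If $\dd_k\to\infty$, a limit of $\xi_k/|\xi_k|$ is a nonzero covector in $E_u^*\oplus E_s^*$ with bounded orbit, which is impossible. If $\dd_k$ has a finite positive limit, a limit of $\rho_k$ lies over $K$ and has bounded orbit but is not in $\Kt_\omega$, which is again impossible.

Suppose $\dd_k\to0$. Prolong the segment $(\Phi^t\rho_k)_{|t|\leq k}$ at both ends by half orbits in $\Kt_{\omega_k}$, with jumps of size at most $2\dd_k$. We apply Lipschitz shadowing \cite[\S1.5]{Pi}: a pseudo-orbit near a hyperbolic set with small jumps of size $\eta$ is $C\eta$-close to a reparametrized orbit, where $C$ depends only on the hyperbolicity constants and on $C^2$ bounds for the flow. The shadowing orbit lies in $\Kt_{\omega_k}$. The transversal displacement of $\Phi^t\rho_k$ from it is at most $C\dd_k$ for $|t|\leq k$, and at least $\dd_k/C$ for $t=0$. Dividing by $\dd_k$ and taking a limit gives a nonzero vector in $Tp^{-1}(\omega)/\RR H_p$ with bounded orbit. This contradicts hyperbolicity and proves \eqref{e:double}.

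Let $U=\bigcap_{|t|\leq T}\varphi^t(U_1)$. For $\rho\in p^{-1}(\omega)$ over $U$ put $F(a)=\max_{|t|\leq a}\dd(\Phi^t\rho)$. Then $F(a+S)\geq2F(a)$ for $a\leq T$. So $F(T)\geq2^{\lfloor T/S\rfloor}\dd(\rho)$, and $F(T)$ is attained within $S$ of $\pm T$. By \eqref{e:distort}, the conclusion holds on $p^{-1}(\omega)$ with $2\Upsilon$ in place of $\Upsilon$ when $T$ is large. A general $\rho$ is moved onto $p^{-1}(\omega)$ by a fiber translation of size $\Ocal(\kappa\dd(\rho))$. This changes $\dd(\Phi^t\rho)$, $|t|\leq T$, by $\Ocal_T(\kappa\dd(\rho))$, so it suffices to take $\kappa$ small.
\end{proof}

\subsection{A calculus adapted to the trapped set}\label{s:calculus}
Let $L$ be a large parameter, $0<h\leq L^{-2}$ and $\varepsilon=Lh^{1/2}$. Whitney's regularized distance gives a smooth function $\DD$, equal to $2|\xi|$ for large $\xi$, with
\[
\varepsilon+\dd\leq\DD\leq C_0(\varepsilon+\dd),\qquad
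|\partial_x^\alpha\partial_\xi^\gamma\DD|\leq C_{\alpha\gamma}\DD^{1-|\alpha|-|\gamma|}\langle\xi\rangle^{|\alpha|}.
\]
Put $\Theta=\DD/\varepsilon\geq1$. Then $\langle\xi\rangle\leq C\Theta$, and $\Theta\circ\Phi^t\leq C_1\Theta$ for $|t|\leq1$. For $w>0$, let $S(w)$ consist of the symbols satisfying, in local coordinates,
\[
|\partial_x^\alpha\partial_\xi^\gamma a|\leq C_{\alpha\gamma}\,w\,(\Theta^{1/4}/\DD)^{|\alpha|+|\gamma|}\langle\xi\rangle^{|\alpha|}.
\]
Let $\Psi^k$ consist of the $h$-quantizations of $S(\Theta^k)$, modulo $\Ocal(h^\infty)$ smoothing operators.

These are the classes of the metric $g=\Theta^{1/2}\DD^{-2}(\langle\xi\rangle^2dx^2+d\xi^2)$, whose Planck function is at most $CL^{-2}\Theta^{-1/2}$. On the $g_\rho$-ball of radius $c\Theta(\rho)^{1/4}$ around $\rho$, both $\Theta$ and $\langle\xi\rangle$ are comparable to their values at $\rho$. For $\rho'$ outside this ball, $\Theta(\rho)$ and $\Theta(\rho')$ are bounded by a power of $1+g_\rho(\rho-\rho')$. Hence $g$ is slowly varying and temperate, and powers of $\Theta$ and $\langle\xi\rangle$ are admissible weights, uniformly in $h,L,\omega$. So the calculus of \cite[\S\S18.5--18.6]{Ho} applies in each chart.

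Kernels are $\Ocal(h^\infty)$ and smooth at fixed distance from the diagonal. The Kuranishi argument for changes of variables applies because the $\xi$-scale of $g$ is $\langle\xi\rangle$ times its $x$-scale. Write $o(1)$ for a quantity tending to $0$ as $L\to\infty$, uniformly in $h$ and $\omega$. We obtain:
\begin{itemize}
\item[(C1)] Products, and conjugates by $e^{-tX}$ for bounded $t$, have the usual local symbol expansions. Each successive order, and each successive remainder, gains a factor $L^{-2}\Theta^{-1/2}$. The leading symbol of $e^{-tX}\Op(a)e^{tX}$ is $a\circ\Phi^{-t}$.
\item[(C2)] If $a\in S(1)$, then $\|\Op(a)\|_{L^2\to L^2}\leq\sup|a|+o(1)$. Operators in $\Psi^0$ are uniformly bounded on every $H^s_h$.
\end{itemize}

\section{Upper bound on the number of resonances}\label{s:upper}

Throughout this section $\omega=hE\in(0,1]$.

\subsection{The escape function}
Fix a smooth $\phi:\RR\to[-1,1]$ equal to $1$ on $(-\infty,2C_1]$ and to $-1$ on $[4C_1,\infty)$. For $T,s>0$ put
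\[
\mathsf r=\frac{\Theta\circ\Phi^T}{\Theta},\qquad m=\Theta^{\,s\phi(\mathsf r)}.
\]
Since $\log\Theta\leq C\Theta^{1/4}$, we have $m^{\pm1}\in S(m^{\pm1})\subset S(\Theta^s)$.

\begin{lem}\label{l:escape}
For all large $T$ there are $\kappa>0$ and a neighbourhood $U$ of $K$, independent of $s$, with the following properties.
\begin{itemize}
\item[(1)] If $x\in U$, $\Theta(\rho)\geq2C_0$ and $|p(\rho)-\omega|\leq\kappa\DD(\rho)$, then $m(\rho)\leq2^{-s}m(\Phi^{-t}\rho)$ for $t\in[T,T+1]$.
\item[(2)] For large $\xi$ in a conic neighbourhood of $E_+^*|_U$, we have $m=\Theta^{-s}$.
\end{itemize}
\end{lem}
\begin{proof}
If $\Theta\geq2C_0$ then $\dd\leq\DD\leq2C_0\dd$. So by Lemma \ref{l:growth}, for any given $\Upsilon\geq8C_1$ we can arrange that the hypotheses of (1) imply
\begin{equation}\label{e:alt}
\Theta(\Phi^{-T}\rho)\geq\Upsilon\Theta(\rho)\quad\text{or}\quad\mathsf r(\rho)\geq\Upsilon.
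\end{equation}
Put $\rho'=\Phi^{-t}\rho$ and $\mathsf q=\Theta(\rho)/\Theta(\rho')$. Since $\mathsf r(\rho')\leq C_1\mathsf q$, we have $m(\rho')=\Theta(\rho')^s$ whenever $\mathsf q\leq2$.

In the first case of \eqref{e:alt}, $\mathsf q\leq C_1/\Upsilon\leq1/2$. Hence $m(\rho)\leq\Theta(\rho)^s\leq2^{-s}m(\rho')$.

In the second case $m(\rho)=\Theta(\rho)^{-s}$. If $\mathsf q\geq2$, this is at most $2^{-s}\Theta(\rho')^{-s}\leq2^{-s}m(\rho')$. If $\mathsf q<2$, it is at most $2^{-s}$, while $m(\rho')\geq1$. This proves (1).

Take $\Upsilon$ larger than the bound in (F1). Then large covectors in $E_+^*$ must satisfy the second case of \eqref{e:alt}. As $\mathsf r$ is homogeneous near infinity, (2) follows.
\end{proof}

\subsection{Localization of resonant states}
Fix $T,\kappa,U$ as in Lemma \ref{l:escape}, with $\varphi^{-T}(\Gamma_+)\subset\Ucal$. Shrink $U$ so that $\varphi^{-t}(U)\subset\Ucal$ for $0\leq t\leq T+1$. By (F1), for large $T'$ there is $\chi\in C_c^\infty(U\cap\varphi^{-T'}(\Ucal);[0,1])$ equal to $1$ near $\varphi^{-T-T'}(\Gamma_+)$. By convexity, $\Gamma_+\cap\supp\chi\subset\varphi^{-T'}(\Gamma_+)$. Hence
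\begin{equation}\label{e:supp}
\chi e^{-tX}(1-\chi)u=0\quad\text{if }\supp u\subset\Gamma_+,\ t\in[T,T+1].
\end{equation}

Cover $\supp\chi$ by finitely many flow boxes in $U$, in which $X=\partial_{x_1}$. Take $\psi\in C_c^\infty((T,T+\tau))$ with $\psi\geq0$ and $\int\psi=1$, where $\tau\leq1$ is small compared with the boxes. Put
\[
G=\int\psi(t)e^{-it(P-E)}dt=\int\psi(t)e^{itE}e^{-tX}dt.
\]

Let $V$ be the sum of the spaces of generalized resonant states for the resonances counted by $\Nloc(E)$. The map $u\mapsto\chi u$ is injective on $V$. Otherwise the $P$-invariant subspace of states vanishing near $K$ would contain an eigenvector. Its support would be a nonempty flow-invariant subset of $\Gamma_+$ staying away from $K$, contrary to (F1).

By \eqref{e:supp}, $\chi G\chi u=\chi\widehat\psi(P|_V-E)u$ for $u\in V$. So $\chi G$ preserves $\chi V$, and its eigenvalues there are the numbers $\widehat\psi(\lambda-E)$. The argument of $e^{-it(\lambda-E)}$ varies by at most $1$ on $\supp\psi$, so these eigenvalues have modulus at least
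\[
c_\beta=\tfrac12e^{-\beta(T+1)}.
\]

Let $s\geq s_0$, $A=\Op(m)$ and $A'=\Op(1/m)$. By (C1), $AA'-1$ and $A'A-1$ lie in $L^{-2}\Psi^0$. So for large $L$, $AA'$ is invertible on $L^2$ and $A$ is injective on $H^{-s}$. By (F2) and Lemma \ref{l:escape}(2), $A\chi V\subset L^2$. Injectivity then gives $v=A'(AA')^{-1}Av$ for $v\in\chi V$. Therefore
\[
\mathcal B=A\chi G\chi A'(AA')^{-1}
\]
preserves the subspace $A\chi V$ of $L^2$, which has dimension $\Nloc(E)$, and all its eigenvalues there have modulus at least $c_\beta$. (Here we use that $\chi G\chi$ acts on $\chi V$ as $\chi G$ does. This follows from \eqref{e:supp} applied to $\chi u$, which is also supported in $\Gamma_+$.)

\subsection{Proof of the upper bound}
\begin{lem}\label{l:split}
We can choose $s$ and then $L$, independently of $h$ and $E$, so that $\mathcal B=\mathcal B_0+\mathcal B_1$ with
\[
\|\mathcal B_0\|_{L^2\to L^2}\leq c_\beta/2,\qquad\|\mathcal B_1\|_{\rm HS}^2\leq Ch^{1/2}\Ncal(\Kt_\omega,h^{1/2}).
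\]
\end{lem}
\begin{proof}
Modulo $\Ocal(h^\infty)$ smoothing operators, $A\chi$ is a sum over the flow boxes of left quantizations $\Op(a)$, where $a\in S(m)$ is supported over $U$ and $|a|\leq(1+o(1))m$. We omit the spatial cutoffs on the right, since moving them produces only such negligible errors. By \eqref{e:distort} we can split $a=a_1+a_2+a_3$, with $a_j\in S(m)$ and $|a_j|\leq|a|$, supported respectively in
\[
\{\Theta\leq4C_0\},\qquad\{|p-\omega|\geq\kappa\DD/2\},\qquad\{\Theta\geq2C_0,\ |p-\omega|\leq\kappa\DD\}.
\]

For $t\in[T,T+1]$, write $\Op(a_3)e^{-tX}\chi A'=B_te^{-tX}$. By (C1) and Lemma \ref{l:escape}(1), $B_t\in\Psi^0$ has symbol bounded by $2^{-s}+o(1)$. So $\|\Op(a_3)G\chi A'\|\leq C2^{-s}+o(1)$, with $C$ independent of $s$.

In a flow box $p=\xi_1$, so
\[
\Op(a_2)=\Op\big(a_2(\xi_1-\omega)^{-k}\big)(hP-\omega)^k.
\]
Integration by parts in $t$ shows that $(hP-\omega)^kG$ is $h^k$ times an operator of the same form as $G$. Moreover $h^ka_2(\xi_1-\omega)^{-k}\in(h/\varepsilon)^kS(\Theta^{s-k})$ and $h/\varepsilon\leq L^{-2}$. Taking $k\geq2s$ gives $\|\Op(a_2)G\chi A'\|=o(1)$.

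The function $\Theta$ is bounded on $\Phi^{-t}(\supp a_1)$. So by (C1),
\[
\Op(a_1)G\chi A'=\Op(a_1)GA''+o(1),
\]
where $A''\in\Psi^0$ is obtained by cutting off the symbol of $\chi A'$ to a region where $\Theta$ is bounded. Factor $G=G_0e^{-iT(P-E)}$. The second factor is bounded on $L^2$. In a flow box, $G_0$ is a Fourier multiplier of modulus $|\widehat\psi((\xi_1-\omega)/h)|$. Hence
\[
\|\Op(a_1)G\|_{\rm HS}^2\leq Ch^{-n}\int_{\Theta\leq4C_0}\Big|\widehat\psi\Big(\frac{\xi_1-\omega}h\Big)\Big|^2dx\,d\xi+\Ocal(h^\infty).
\]
The domain of integration is covered by $\Ncal(\Kt_\omega,\varepsilon)\leq\Ncal(\Kt_\omega,h^{1/2})$ balls of radius $C\varepsilon$. Each contributes at most $Ch\varepsilon^{2n-1}=CL^{2n-1}h^{n+1/2}$ to the integral.

Let $\mathcal B_1$ be the sum of the operators $\Op(a_1)GA''(AA')^{-1}$. The rest of $\mathcal B$ has norm at most $C2^{-s}+o(1)$ with $C$ independent of $s$. Choose $s$ large and then $L$ large.
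\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
If $h>L^{-2}$, then $E<L^2$ and \eqref{e:upper} is trivial. Otherwise let $N=\Nloc(E)$, and take an orthonormal basis $(v_j)$ of $A\chi V$ in which $\mathcal B$ is triangular. Then
\[
c_\beta N\leq\sum_j|\langle\mathcal Bv_j,v_j\rangle|\leq\tfrac12c_\beta N+N^{1/2}\|\mathcal B_1\|_{\rm HS},
\]
which proves \eqref{e:upper}. Part (1) is the case $h=1/E$.

For (2), take $h=E^{-2/(1+\vartheta)}$, so that $\omega h^{\vartheta/2}=h^{1/2}$. The set $\Kt_\omega$ is the graph over $K$ of $\omega$ times a $\vartheta$-H\"older one-form. Hence $\Ncal(\Kt_\omega,h^{1/2})\leq C\Ncal(K,h^{1/2})$. The last quantity is $\Ocal(h^{-\delta_0/2-\epsilon})$ and also $\Ocal(h^{-n/2})$.
\end{proof}

\section{Roof functions with few resonances}\label{s:roof}

\subsection{Admissible roof functions}
Let $\sigma$ be the full shift on the letters $a_1,b_1,a_2,b_2$. We say that $a_i$ has \emph{type} $a$, that $b_i$ has type $b$, and that both have \emph{colour} $i$. Fix a transcendental number $\Lambda>4$. For $l\geq1$ put
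\[
w_l(a_i)=z_l=\Lambda^{-l},\qquad w_l(b_i)=\zeta_l=(-1)^{l-1}\Lambda^{-l},
\]
and extend $w_l$ multiplicatively to words. For a positive continuous function $r$ on the shift space, define for $\Im\lambda>0$
\begin{equation}\label{e:Drl}
D_{r,l}(\lambda)=\exp\Big(-\sum_{k\geq1}\frac1k\sum_{\sigma^k\mathbf y=\mathbf y}\ \prod_{j=0}^{k-1}w_l(y_j)e^{i\lambda r(\sigma^j\mathbf y)}\Big).
\end{equation}
Let $1_W$ be the indicator function of an occurrence of the word $W$ at position $0$.

\begin{defi}
A set $\Wcal$ of words is \emph{nested} if each of its words begins with type $a$ and ends with type $b$, and any two occurrences of its words in a sequence are disjoint or contained one in the other. A roof function is \emph{admissible} if
\[
r=\sum_{\text{letters }\ell}r_\ell1_\ell+\sum_{W\in\Wcal}r_W1_W,
\]
where $\Wcal$ is finite and nested, the coefficients are rational, $r_{b_i}=2r_{a_i}$, and $\sum_i|r_{a_i}-1|+\sum_{W\in\Wcal}|r_W|<1/4$.
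\end{defi}

An admissible roof takes values in $[1/2,5/2]$. By \eqref{e:tile} below, $D_{r,l}$ is then an exponential polynomial. This section proves the following approximation result.

\begin{prop}\label{p:main}
Let $r$ be admissible, $\beta,\eta>0$ and $J\geq1$. Let $C_W>0$ be arbitrary numbers indexed by all words, including single letters. There is an admissible $r'$ such that, for $l\leq J$:
\begin{itemize}
\item[(1)] $\sum_WC_W|r'_W-r_W|\leq\eta$, and $|D_{r',l}-D_{r,l}|\leq\eta$ on $\{|\lambda|\leq1/\eta\}$;
\item[(2)] for all large $E$, $D_{r',l}$ has at most $\eta E$ zeros in $\{|\Re\lambda|\leq E,\ \Im\lambda>-\beta\}$.
\end{itemize}
\end{prop}

We need two combinatorial lemmas. The first is a case of the Goulden--Jackson cluster method \cite{GJ}. Give each letter a weight and each word $W$ of a finite nested set $\Wcal$ a factor $f_W$. Let $\wt(V)$ be the product of the weights of the letters of $V$ and the factors of all occurrences inside $V$. Let $\wt^-(W)$ be $\wt(W)$ with the factor $f_W$ omitted.

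Suppose the words of $\Wcal$ have length at most $k$, where $k\geq2$. The transfer matrix $\bA$ is indexed by words of length $k-1$. Each word $V$ of length $k$ gives one entry, from its prefix to its suffix. This entry is the weight of the first letter of $V$ times the factors of the prefixes of $V$ that lie in $\Wcal$. Then $\tr\bA^j$ is the weighted sum over $j$-periodic sequences.

\begin{lem}\label{l:tile}
As formal series graded by length,
\begin{equation}\label{e:tile}
\det(1-\bA)=1-\sum_\ell\wt(\ell)-\sum_{W\in\Wcal}\big(\wt(W)-\wt^-(W)\big)=\Big(\sum_V\wt(V)\Big)^{-1},
\end{equation}
where $V$ runs over all finite words, including the empty one.
\end{lem}
\begin{proof}
Write each factor as $1+(f_W-1)$ and expand, so that each term selects a set of occurrences. The maximal selected occurrences are disjoint. Sum over the selections inside them. What remains is a sum over tilings by letters, of weight $\wt(\ell)$, and by words $W$, of weight $\wt(W)-\wt^-(W)$. This gives the second equality.

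In a $j$-periodic sequence no occurrence is longer than $j$, since it would partly overlap its translate. So $\tr\bA^j$ is the sum over $j$-periodic tilings. Hence $\sum_j\tr\bA^j/j$ is minus the logarithm of the middle expression.
\end{proof}

Let $\mathcal C_k$ be the set of words in which a string of $k$ letters of type $a$ occurs only once, as a prefix, and a string of $k$ letters of type $b$ occurs only once, as a suffix.

\begin{lem}\label{l:nested}
Let $\Wcal$ be nested, with words of length at most $k$.
\begin{itemize}
\item[(1)] Distinct occurrences of words of $\mathcal C_k$ are disjoint, and $\Wcal\cup\mathcal C_k$ is nested.
\item[(2)] If $V$ ends with $k$ letters of type $b$, or $V'$ begins with $k$ letters of type $a$, then $\wt(VV')=\wt(V)\wt(V')$ for the weights defined by $\Wcal$.
\end{itemize}
\end{lem}
\begin{proof}
An occurrence from $\Wcal$ crossing the junction in (2) would begin with type $b$ or end with type $a$. This proves (2). It also shows that such an occurrence cannot cross an end of a word of $\mathcal C_k$.

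Let $W,W'\in\mathcal C_k$. If $W'$ starts inside $W$ at a later position, its initial string lies inside $W$ or covers the last letter of $W$, and both are impossible. If they start together, uniqueness of the final string gives $W=W'$.
\end{proof}

\subsection{A determinant in two variables}
Fix $r,\beta,J$ as in Proposition \ref{p:main} and a small $\epsilon>0$. From now on $l\leq J$. The large parameter is an integer $q$ divisible by all denominators of the coefficients of $r$, and $Q=q^2$. Constants do not depend on $q$, and $o(1)$ refers to $q\to\infty$.

Let $n_0\geq1$ bound the lengths of the words in $\Wcal$, and let $n_1=n_0+5$. Define ten \emph{special words} in $\mathcal C_{n_1}$ by
\[
S_{i,j}=a_i^{n_1}\,b_i^{n_0+j}\,a_i^{n_0}\,b_i^{n_0+4-j}\,a_i^{n_0}\,b_i^{n_1},\qquad i=1,2,\quad0\leq j\leq4.
\]
Let $n_2$ be their common length. For fixed $i$ they contain each letter, and each word of $\Wcal$, equally often.

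Introduce variables $x=(x_1,x_2)$. A letter $\ell$ of colour $i$ gets the weight $w_l(\ell)x_i^{Qr_\ell}$. A word $W\in\Wcal$ whose first letter has colour $i$ gets the factor $x_i^{Qr_W}$. The words $S_{i,0},\dots,S_{i,4}$ get the factors
\[
1,\quad x_1,\quad x_1^q,\quad x_2,\quad x_2^q.
\]
Then $\wt(V)=w_l(V)x^{\alpha(V)}$ for a \emph{label} $\alpha(V)\in\ZZ_{\geq0}^2$, with $Q|V|/2\leq|\alpha(V)|\leq3Q|V|$. Let $D_l(x)$ be the polynomial \eqref{e:tile}.

By Lemma \ref{l:tile}, neither $D_l$ nor $\sum_{|V|=k}\wt(V)$ changes if all special factors are replaced by their average
\[
\mu(x)=\tfrac15(1+x_1+x_1^q+x_2+x_2^q).
\]
Let $\bA_l(x)$ be the transfer matrix with the averaged factors, so that $D_l=\det(1-\bA_l)$. Its size does not depend on $q$ or $\epsilon$. Its nonzero entries have the form $\pm z_lx_i^{Qr}\mu^e$, where $r$ stands for a value of the roof and $e\in\{0,1\}$.

For $u_1,u_2,v\geq0$, let $\bA_l^+(u,v)$ have the entries $z_lu_i^rv^e$ instead, and let $\varrho_l(u,v)$ be its spectral radius. This function is continuous, nondecreasing and independent of $q$. The fixed sequences $a_i^\infty$ show that $\varrho_l\leq3$ implies $u_i\leq C_0$, where $C_0\geq1$ depends only on $J$. Put
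\[
\mathcal Y=[0,C_0]^2\times[0,2],\qquad B=\max(\beta+1,\log C_0),\qquad\mathbb D=\{|x_1|,|x_2|\leq e^{B/Q}\}.
\]
For $\xi\in[0,\infty)^2$ write $\varrho_l[\xi]=\varrho_l(\xi_1^Q,\xi_2^Q,\mu(\xi))$. We also write $|x|=(|x_1|,|x_2|)$.

If $u\neq0$, then $\varrho_l$ is strictly increasing in $v$. Indeed, $\det(1-\bA_l^+/\varrho)$ vanishes at $\varrho=\varrho_l>0$ by Perron--Frobenius. For fixed $\varrho>0$ it is an affine function of $v$ with nonzero slope, by \eqref{e:tile}.

Call $x\in\mathbb D$ \emph{oscillating} if $|x_i|\geq e^{-\epsilon}$ and $|\arg x_i|\geq\epsilon$ for some $i$. The terms $1+x_i$ in $\mu$ then give
\begin{equation}\label{e:mu}
|\mu(x)|\leq\mu(|x|)-c_0,\qquad c_0=c_0(\epsilon)>0.
\end{equation}
By strict monotonicity and compactness there is $c\in(0,1)$ such that
\begin{equation}\label{e:gap}
(u,v)\in\mathcal Y,\quad v\geq c_0,\quad\varrho_l(u,v)\leq e^c\quad\Longrightarrow\quad\varrho_l(u,v-c_0)\leq e^{-2c}.
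\end{equation}
Define
\[
\Omega_l=\{x\in\CC^2:\varrho_l[|x|]\leq e^c\}\subset\mathbb D.
\]
For large $q$ we have $\mu(|x|)\leq2$ on $\mathbb D$.

\subsection{A target function with few zeros}
Put $k_0=\lfloor Q/8\rfloor$ and fix $k_1$ with $\cos^{k_1}(\epsilon/2)\leq\epsilon$. Define Laurent polynomials
\begin{gather*}
\chi(y)=\sum_{j\geq k_0\cos^2\epsilon}\binom{k_0}j\upsilon^j(1-\upsilon)^{k_0-j},\qquad\upsilon=\frac{(1+y)^2}{4y},\\
\psi_i(x)=\chi(x_i)+(1-\chi(x_i))\Big(\frac{x_1+x_2}{2x_i}\Big)^{k_1}.
\end{gather*}

\begin{lem}\label{l:cutoff}
Let $q$ be large, $x\in\mathbb D$, and let $r$ be a value of the roof.
\begin{itemize}
\item[(1)] $\psi_ix_i^{Qr}$ is a polynomial vanishing to order at least $Q/4$ at $0$, and $\psi_i=1$ when $x_1=x_2$.
\item[(2)] $|\psi_ix_i^{Qr}|\leq|x_i|^{Qr}+o(1)$.
\item[(3)] If $|x_i|\leq e^{-\epsilon}$ or $|\arg x_i|\leq\epsilon$, then $|(\psi_i-1)x_i^{Qr}|\leq e^{-c'Q}$, with $c'>0$.
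\item[(4)] If $|x_1|=|x_2|=e^{B/Q}$, $|\arg x_i|\geq3\epsilon$ and $|\arg(x_2/x_1)|\geq\epsilon$, then $|\psi_i|\leq2\epsilon$.
\end{itemize}
\end{lem}
\begin{proof}
Part (1) follows from $r\geq1/2$. Write $x_i=e^{s+i\theta}$. Then
\[
|\upsilon|=\tfrac12(\cosh s+\cos\theta),\qquad|1-\upsilon|=\tfrac12(\cosh s-\cos\theta).
\]
So $|\chi|+|1-\chi|\leq(\cosh s)^{k_0}$, and $|\psi_i|\leq(\cosh s)^{k_0}e^{k_1(B/Q-s)}$. The last expression is $1+o(1)$ when $|s|\leq Q^{-2/3}$. For $s\leq0$ it gives $|\psi_ix_i^{Qr}|\leq Ce^{sQ/4}$. This proves (2), and also (3) when $s\leq-\epsilon$.

Next, $|\chi|$ and $|1-\chi|$ are bounded by $(\cosh s)^{k_0}$ times the upper and lower tails of a binomial distribution. Its success probability is $\frac12(1+\cos\theta/\cosh s)$, and the threshold is $\frac12(1+\cos2\epsilon)k_0$. For small $\epsilon$ we have $\cos\epsilon/\cosh\epsilon>\cos2\epsilon$. So Hoeffding's inequality gives the rest of (3). In the situation of (4) it gives $\chi(x_i)=o(1)$, and (4) follows from the choice of $k_1$.
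\end{proof}

Let $\widetilde\bA_l$ be obtained from $\bA_l$ by multiplying by $\psi_i$ each entry whose first letter has colour $i$. For an integer $C_1$ to be fixed in Lemma \ref{l:supply}, put $N=C_1q$ and
\[
F_l=\det(1-\widetilde\bA_l)\,e^{g_l},\qquad g_l=\sum_{k<N}\frac1k\big(\tr\widetilde\bA_l^k-\tr\bA_l^k\big).
\]
Let $\mathfrak m(f)$ be the mean of $\log|f|$ over the torus $|x_1|=|x_2|=e^{B/Q}$.

\begin{lem}\label{l:target}
For large $q$, the entire function $F_l$ has real Taylor coefficients and satisfies:
\begin{itemize}
\item[(1)] $F_l-D_l$ vanishes on $\{x_1=x_2\}$, and to order at least $NQ/4$ at $0$;
\item[(2)] $|F_l|+|D_l|\leq C$ on $\Omega_l$;
\item[(3)] $\mathfrak m(F_l)\leq C_*\epsilon$, where $C_*$ depends only on $r,\beta,J$.
\end{itemize}
\end{lem}
\begin{proof}
Near $0$ we have $\log(F_l/D_l)=\sum_{k\geq N}(\tr\bA_l^k-\tr\widetilde\bA_l^k)/k$. So (1) follows from Lemma \ref{l:cutoff}(1).

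Both matrices are bounded on $\mathbb D$, so for (2) it suffices to bound $g_l$. If $x\in\Omega_l$ is not oscillating, Lemma \ref{l:cutoff}(3) gives $|g_l|\leq C^Ne^{-c'Q}$. This is at most $1$ because $N=C_1q$ and $Q=q^2$. Suppose $x$ is oscillating. By \eqref{e:mu} and Lemma \ref{l:cutoff}(2), both matrices are dominated entrywise by
\[
\bA_l^+\big(|x_1|^Q,|x_2|^Q,\mu(|x|)-c_0\big)+o(1).
\]
By \eqref{e:gap} their spectral radii are at most $e^{-c}$. So the traces are $\Ocal(e^{-ck})$ and $g_l$ is bounded.

Since $g_l(0)=0$, we have $\mathfrak m(F_l)=\mathfrak m(\det(1-\widetilde\bA_l))$. On the torus, the entries of $\widetilde\bA_l$ are bounded by a constant independent of $\epsilon$. By Lemma \ref{l:cutoff}(4) they are $\Ocal(\epsilon)$ outside a set of measure $\Ocal(\epsilon)$. This proves (3).
\end{proof}

\subsection{Words available for corrections}
A \emph{block} of length $L$ is a word of that length ending with $a_1^{n_2}b_1^{n_2}$ or $a_2^{n_2}b_2^{n_2}$. Put
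\[
B_l(\xi)=\sum_{V\text{ block}}z_l^L\xi^{\alpha(V)},\qquad\xi\in[0,\infty)^2.
\]

\begin{lem}\label{l:blocks}
There are $L\geq2n_2+2$ and $c_1>0$, independent of $q$, such that $B_l(\xi)\leq1$ implies $e^{2c_1/Q}\xi\in\Omega_l$.
\end{lem}
\begin{proof}
Use the positive weights defining $\bA_l^+$. By Lemma \ref{l:nested}(2), $B_l$ is the total weight $G_{L-2n_2}$ of all words of length $L-2n_2$, times the total weight of the two endings. So it is a continuous function, independent of $q$, of $(u,v)=(\xi_1^Q,\xi_2^Q,\mu(\xi))$.

By Lemma \ref{l:tile}, $\limsup G_k^{1/k}=\varrho_l(u,v)$. Hence each point of the compact set $\mathcal Y\cap\{\varrho_l=e^{c/2}\}$ has a neighbourhood on which $B_l>1$ for some $L$. Concatenations of blocks are blocks, so $B_l>1$ persists for multiples of $L$. One $L$ therefore works on all these compact sets.

By monotonicity, $B_l(\xi)\leq1$ now implies $\varrho_l[\xi]<e^{c/2}$. The entries of $\bA_l$ have degree at most $3Q$, so we may take $c_1=c/12$.
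\end{proof}

Let $e_1,e_2$ be the standard basis of $\ZZ^2$, and write $H[\alpha]$ for the coefficient of $x^\alpha$ in $H$.

\begin{lem}\label{l:supply}
There are $\eta_1>0$ and $C_1$ such that the following holds for large $q$. Let $l\leq J$, let $\alpha\in\ZZ_{\geq0}^2$ satisfy $t:=|\alpha|/Q\geq C_1q/5$, and put $d=\lfloor\eta_1t\rfloor$. Then there are integers $\mathfrak M,k_*\geq1$ and families $\mathcal F_{i,j}\subset\mathcal C_{2L}$, for $i=1,2$ and $0\leq j\leq d$, such that:
\begin{itemize}
\item[(1)] $\mathcal F_{i,j}$ consists of $4^d\mathfrak M$ words of label $\alpha+e_i$ and length $k_*+j$;
\item[(2)] for $l'\leq J$ and $W\in\mathcal F_{i,j}$, $w_{l'}(W)=\gamma_{l'}\zeta_{l'}^j$, where $\gamma_{l'}=\pm z_{l'}^{k_*}$ does not depend on $i,j,W$;
\item[(3)] if $H$ is entire and $|(x_1-x_2)H|\leq1$ on $\Omega_l$, then $|H[\alpha]|\leq e^{-q}\,\mathfrak M\,z_l^{k_*}$.
\end{itemize}
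\end{lem}
\begin{proof}
By symmetry assume $\alpha_1\geq\alpha_2$, and write $a=a_1$, $b=b_1$. In this proof constants do not depend on $\eta_1$ or $C_1$. The words
\[
I_0=a^{n_2}b^{n_2+1},\qquad I_1=a^{n_2+2}b^{n_2}
\]
have the same label, since $r_b=2r_a$, and $w_{l'}(I_1)=\zeta_{l'}w_{l'}(I_0)$. Call $S_{1,0}b^{n_2},\dots,S_{1,4}b^{n_2}$ \emph{adjusters}. We use words of the form
\begin{equation}\label{e:word}
a^{2L}b^{n_2}\cdot(\text{blocks})\cdot(\text{adjusters})\cdot I_1^jI_0^{d-j}\cdot(2d\text{ factors }I_0I_1\text{ or }I_1I_0)\cdot ab^{2L}.
\end{equation}
Each block, adjuster and $I_\bullet$ has length at most $L$, contains a letter of type $a$, and ends with $n_2$ letters of type $b$. So the word lies in $\mathcal C_{2L}$, and its label is the sum of the labels of the pieces.

\emph{Choice of the blocks.} The pieces other than blocks and adjusters have total label $R_0e_1$, independent of $j$. With $C_2$ a constant fixed below, put
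\[
\alpha'=\alpha-Re_1,\qquad R=R_0+C_2qQ\leq C(q+d)Q.
\]
For $\eta_1$ small and $C_1$ large, $\alpha_1'\geq|\alpha|/4$. Let $\xi$ maximize $\xi^{\alpha'}$ on the compact set $\{B_l\leq1\}$, taking $\xi_2=0$ if $\alpha_2=0$. The numbers $p_V=z_l^L\xi^{\alpha(V)}$ sum to $1$. By Lagrange multipliers,
\[
\alpha'=\nu\sum_Vp_V\alpha(V)\quad\text{for some }0<\nu\leq2t.
\]
Use each block $V$ exactly $\lfloor\nu p_V\rfloor$ times, and let $\mathfrak M$ be the number of orderings. Stirling's formula gives
\begin{equation}\label{e:types}
\mathfrak M\geq t^{-C}\prod_Vp_V^{-\nu p_V}=t^{-C}z_l^{-\nu L}\xi^{-\alpha'}.
\end{equation}

\emph{Choice of the adjusters.} They must have total label $\alpha''+e_i$, where
\[
\alpha''=C_2qQe_1+\sum_V\big(\nu p_V-\lfloor\nu p_V\rfloor\big)\alpha(V)\in\ZZ_{\geq0}^2.
\]
Their labels are $p_0e_1$ plus one of $0,e_1,qe_1,e_2,qe_2$, where $Q\leq p_0\leq CQ$. Take $k'=\lfloor\alpha''_1/p_0\rfloor$ adjusters. The vector $\alpha''+e_i-k'p_0e_1$ has coordinates in $[0,Cq^2]$. So it is a sum of at most $C'q$ of the vectors $e_1,qe_1,e_2,qe_2$, with $C'$ independent of $C_2$. Fix $C_2$ so that $k'\geq C'q$. Then a suitable sequence of $k'$ adjusters exists for each $i$.

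Varying the order of the blocks and the $2d$ binary choices gives $4^d\mathfrak M$ distinct words. All adjusters have the same letter counts. So (1) and (2) hold, with $k_*\leq\nu L+C(q+d)$.

\emph{Proof of (3).} The point $(e^{-C/Q},e^{-C/Q})$ lies in $\{B_l\leq1\}$ for a suitable $C$, so $\xi^{\alpha'}\geq e^{-Ct}$. As $\xi_2^Q\leq C_0$ and $\alpha'_1\geq Qt/4$, this gives $\xi_1\geq e^{-C/Q}$. Hence $\xi^{-\alpha}\leq e^{C(q+d)}\xi^{-\alpha'}$.

Multiply the larger coordinate of $\xi$ by $e^{2c_1/Q}$ and the other by $e^{c_1/Q}$. The torus with these radii lies in $\Omega_l$ by Lemma \ref{l:blocks}, and $|x_1-x_2|\geq1/(CQ)$ on it. Cauchy's inequality and \eqref{e:types} give
\[
|H[\alpha]|\leq CQe^{-c_1t}\xi^{-\alpha}\leq Q\,t^Ce^{C(q+d)-c_1t}\,\mathfrak Mz_l^{k_*}.
\]
Choose $\eta_1$ small and $C_1$ large so that $C(q+d)+q\leq c_1t/2$. Then (3) holds for large $q$.
\end{proof}

The next lemma is the only place where we use that $\Lambda$ is transcendental.

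\begin{lem}\label{l:digits}
For every $B'>0$ there is $C$ with the following property. If $d\geq C$ and $v\in\RR^J$, there is $f\in\ZZ[z]$ of degree at most $d$, with coefficients bounded by $C(|v|+2^d)$, such that $|f(\zeta_l)-v_l|\leq e^{-B'd}$ for $l\leq J$.
\end{lem}
\begin{proof}
Apply the pigeonhole principle to the polynomials of degree less than $k$ with integer coefficients in $[0,2^k/k)$. For a large fixed $k$ it gives a nonzero $h\in\ZZ[z]$ of degree less than $k$, whose coefficients have absolute sum at most $2^k$, with $|h(\zeta_l)|\leq e^{-2B'k}$ for $l\leq J$. By transcendence, $h(\zeta_l)\neq0$.

Round the coefficients of the Lagrange interpolation polynomial for $v$. This gives $f_0\in\ZZ[z]$ of degree less than $J$, with coefficients $\Ocal(1+|v|)$ and $|f_0(\zeta_l)-v_l|\leq J$. Repeat this with the bounded vector $(v_l-f_0(\zeta_l))/h(\zeta_l)$ to obtain $f_1$, and so on. Then $f=\sum_{i\leq i_0}f_ih^i$, with $i_0=\lfloor(d-J)/k\rfloor$, has error at most $Je^{-2B'ki_0}$ and satisfies the stated bounds.
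\end{proof}

\subsection{Proof of Proposition \ref{p:main}}
We select words $W$ from the families of Lemma \ref{l:supply} and add them to the nested set. A word taken from $\mathcal F_{1,j}$ gets the factor $x_2/x_1$, and one taken from $\mathcal F_{2,j}$ gets $x_1/x_2$. By Lemmas \ref{l:tile} and \ref{l:nested}(1), this adds to $D_l$ exactly
\begin{equation}\label{e:move}
+w_l(W)x^\alpha(x_1-x_2)\quad\text{or}\quad-w_l(W)x^\alpha(x_1-x_2)
\end{equation}
respectively, whatever other words are selected. Let $c_{l,\alpha}$ be the resulting total coefficient of $x^\alpha(x_1-x_2)$.

\emph{Step 1: selection.} We arrange that, as formal power series,
\begin{equation}\label{e:goal}
D_l+(x_1-x_2)\sum_\alpha c_{l,\alpha}x^\alpha=F_l\,e^{(x_1-x_2)\mathcal E_l},\qquad|\mathcal E_l[\alpha]|\leq e^{-(B+2)|\alpha|/Q},
\end{equation}
with $\mathcal E_l[\alpha]$ real and $c_{l,\alpha}=\mathcal E_l[\alpha]=0$ for $|\alpha|<NQ/5$. These bounds make $\mathcal E_l$ holomorphic near $\mathbb D$. They also make all its partial sums $o(1)$ on $\mathbb D$.

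Suppose the choices have been made for $|\alpha|<k$, and let $\mathcal E_l^{<k}$ be the corresponding partial sum. Put
\[
H_l^k=\frac{F_l\exp\big((x_1-x_2)\mathcal E_l^{<k}\big)-D_l}{x_1-x_2}.
\]
This function is entire by Lemma \ref{l:target}(1). The induction hypothesis is that $H_l^k[\alpha]=c_{l,\alpha}$ for $|\alpha|<k$. By the same lemma it holds at the start, $k=\lceil NQ/5\rceil$.

Fix $\alpha$ with $|\alpha|=k$ and $l\leq J$, and take the data of Lemma \ref{l:supply}. By Lemma \ref{l:target}(2), $(x_1-x_2)H^k_l$ is bounded on $\Omega_l$ uniformly in $k$ and $q$. So Lemma \ref{l:supply}(3) gives $|H_l^k[\alpha]/\gamma_l|\leq\mathfrak M$.

Apply Lemma \ref{l:digits} with $B'=(B+3)/\eta_1$ to the vector whose $l$-th entry is $H_l^k[\alpha]/\gamma_l$ and whose other entries vanish. For large $q$, the resulting polynomial $\sum_jf^{(j)}z^j$ satisfies
\[
|f^{(j)}|\leq C(\mathfrak M+2^d)\leq\frac{4^d\mathfrak M}{2J}.
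\]
Select $|f^{(j)}|$ words, from $\mathcal F_{1,j}$ if $f^{(j)}>0$ and from $\mathcal F_{2,j}$ otherwise. Over all $\alpha$ and $l$, at most $2J$ families share a given label and length. Treating them in order of increasing size, we can therefore keep all selected words distinct.

Sum over $l$ and use \eqref{e:move} and Lemma \ref{l:supply}(2). For every $l\leq J$ the number
\[
\mathcal E_l[\alpha]:=c_{l,\alpha}-H_l^k[\alpha]
\]
has modulus at most $Je^{-B'd}\leq e^{-(B+2)|\alpha|/Q}$. Since $F_l(0)=1$, the function $H_l^{k+1}$ agrees with $H_l^k+\sum_{|\alpha|=k}\mathcal E_l[\alpha]x^\alpha$ up to degree $k$. This completes the induction and proves \eqref{e:goal}.

\emph{Step 2: truncation.} Keep only the words selected for $|\alpha|\leq k$, and let $D_l'$ be the resulting polynomial \eqref{e:tile}. As $k\to\infty$ it converges uniformly on $\mathbb D$ to the right side of \eqref{e:goal}. The value of $\mathfrak m$ on that limit is $\mathfrak m(F_l)\leq C_*\epsilon$. Now $\mathfrak m$ is upper semicontinuous under uniform convergence, as one sees by replacing $\log|f|$ with $\log(|f|+\eta')$ and letting $\eta'\downarrow0$. So we can fix $k$ with $\mathfrak m(D_l')\leq2C_*\epsilon$ for all $l\leq J$.

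\emph{Step 3: return to one variable.} For a large integer $m$ substitute
\[
x_1=\tau^m,\qquad x_2=\tau^{m+1},\qquad\tau=e^{i\lambda/(Qm)}.
\]
Then $D_l'$ becomes $D_{r',l}(\lambda)$ for a roof $r'$ that differs from $r$ in three ways:
\begin{itemize}
\item the coefficients of letters and old words beginning with colour $2$ are multiplied by $1+1/m$;
\item the ten special words have coefficients at most $2/q$;
\item the finitely many selected words have coefficients $\pm1/(Qm)$.
\end{itemize}
The special words were fixed before $q$, and the selected words before $m$. For a fixed finite set of words, $D_{r,l}$ depends continuously on the coefficients. So, taking first $q$ and then $m$ large, $r'$ is admissible and satisfies (1).

As $m\to\infty$, the image of the circle $|\tau|=e^{B/(Qm)}$ equidistributes on the torus defining $\mathfrak m$. By the same semicontinuity argument, the mean of $\log|D_l'(\tau^m,\tau^{m+1})|$ over this circle is at most $3C_*\epsilon$ for large $m$. We have $D_l'(0)=1$ and $B\geq\beta+1$. So by Jensen's formula there are at most $3C_*\epsilon Qm$ zeros in $|\tau|<e^{\beta/(Qm)}$.

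Thus $D_{r',l}$ has at most $3C_*\epsilon Qm$ zeros with $\Im\lambda>-\beta$ in each period of length $2\pi Qm$. Since $C_*$ does not depend on $\epsilon$, choosing $\epsilon\leq\eta/(6C_*)$ at the outset gives (2).\qed

\section{Axiom A flows with the transversality condition}\label{s:axioma}

\subsection{Proof of Theorem \ref{t:axioma}}
By (F4), it suffices to count the resonances of finitely many open hyperbolic systems whose trapped sets lie in $K$. As $X$ is real, their resonances are symmetric under $\lambda\mapsto-\bar\lambda$. Sum the bounds (1) and (2) of Theorem \ref{t:upper} over the windows centred at $1,2,\dots,\lceil E\rceil$.\qed

\subsection{A flow whose closed orbits lie in a horseshoe}
Take Smale's horseshoe diffeomorphism $f$ of $S^2$ with four legs \cite{Sm}, as follows. A smooth disc $\mathsf N$ consists of a square $\mathsf R$, a bottom cap $\mathsf C_0$ and a top cap. The map $f$ sends $\mathsf N$ into its interior and both caps into the interior of $\mathsf C_0$. The cap $\mathsf C_0$ lies in the basin of a sink, and the complement of $\mathsf N$ lies in the basin of a source.

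The set $\mathsf N\cap f^{-1}(\mathsf R)$ consists of four horizontal strips of $\mathsf R$, named $a_1,b_1,a_2,b_2$ from bottom to top. On them $f$ is affine, with derivative $\operatorname{diag}(\Lambda^{-1},\Lambda)$ on type $a$ and its negative on type $b$. The horseshoe $K_f=\bigcap_kf^k(\mathsf R)$ is identified with the full shift.

Let $c_-=\partial\mathsf N$. Let $c_+$ bound a smooth disc in $\mathsf C_0\cap\operatorname{int}\mathsf N$ that contains $f(\mathsf N)\cap\mathsf C_0$, chosen so that $c_+$ meets $f(\mathsf N)$ only along the bottom side of $\mathsf R$. Inside $\mathsf R$, the stable leaves of $K_f$ are horizontal segments. The unstable leaves and the curves $f^k(c_-)$, $k\geq1$, are vertical there. Hence
\begin{equation}\label{e:trans}
c_-\pitchfork W^s(K_f),\qquad c_+\pitchfork W^u(K_f),\qquad c_+\pitchfork f^k(c_-)\quad(k\in\ZZ).
\end{equation}

Consider the suspension flow on the mapping torus of $f$, which is diffeomorphic to $S^2\times S^1$. Surround its attracting closed orbit by a thin solid torus with boundary transverse to the flow. The flow lines through $c_+$ meet this boundary in a meridian. Inside the solid torus, replace the vector field by a gradient-like one, unchanged near the boundary, with one sink and one saddle. We choose it so that the two-dimensional stable manifold of the saddle meets the boundary in this meridian. This is possible because a solid torus is a ball with a $1$-handle whose belt circle is any prescribed meridian. Do the same, with time reversed, for the repelling closed orbit and $c_-$.

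Call the resulting vector field $X_0$. Its nonwandering set consists of four hyperbolic fixed points and the suspension of $K_f$. Intersections of invariant manifolds involving the sink or the source are automatically transverse. Those of the horseshoe with itself lie in the horseshoe and are transverse. The three remaining kinds are transverse by \eqref{e:trans}. So $X_0$ is Axiom A with the strong transversality condition, and so is every smooth time change of it.

\subsection{Proof of Theorem \ref{t:sparse}}
For each word $W$ fix $\chi_W\in C^\infty(S^2;[0,1])$ equal to $1_W$ on $K_f$. Choose an increasing sequence $J_k$ with $8e^{3k}\Lambda^{-J_k}\leq1$. Start from the admissible roof $r_0=1+1_{b_1}+1_{b_2}$.

Given $r_{k-1}$, let $r_k$ be the roof from Proposition \ref{p:main} with
\[
\beta=k,\qquad J=J_k,\qquad C_W=1+\|\chi_W\|_{C^k},\qquad\eta=\eta_k\leq\frac{2^{-k}}{10J_k^2}.
\]
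Then choose $E_k\geq k$ so that part (2) of the proposition applies with $E=E_k+1$. Put
\[
Y_k=\{|\lambda|\leq E_k,\ \Im\lambda\geq1-k\}.
\]
By Hurwitz's theorem, for $l\leq J_k$ every entire function close enough to $D_{r_k,l}$ on $\{|\lambda|\leq E_k+1\}$ has at most $\eta_k(E_k+1)$ zeros in $Y_k$. We take the later $\eta_j$ small enough that the limit of the $D_{r_j,l}$ is this close.

The roofs $r_k$ converge uniformly to a function $r$ with values in $[1/2,5/2]$. The functions $D_{r_k,l}$ converge locally uniformly on $\CC$, and by \eqref{e:Drl} their limit is an entire continuation of $D_{r,l}$. The series
\[
\tilde r=\chi_{b_1}+\chi_{b_2}+\sum_{k\geq1}\sum_W(r_{k,W}-r_{k-1,W})\chi_W
\]
converges in $C^\infty(S^2)$. It satisfies $\tilde r\geq-1/10$, and $1+\tilde r=r$ on $K_f$.

Take $\theta\in C_c^\infty((0,1);[0,2])$ with $\int\theta=1$. In the coordinates $(y,t)$ of the mapping torus, set
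\[
X=\frac{X_0}{1+\tilde r(y)\theta(t)}.
\]
The return time of this flow over $K_f$ is $r$.

Consider a $k$-periodic sequence, and let $\varsigma=\pm1$ according as its period contains an even or odd number of letters of type $b$. The corresponding closed orbit has
\[
\frac1{|\det(I-\mathcal P_\gamma)|}=\frac{\Lambda^{-k}}{(1-\varsigma\Lambda^{-k})^2}=\sum_{l\geq1}l\,\varsigma^{l-1}\Lambda^{-lk}.
\]
So the function in (F3) is
\[
Z(\lambda)=\prod_{l\geq1}D_{r,l}(\lambda)^l.
\]
For $l>J_k$ and $\Im\lambda\geq-k$, the series in \eqref{e:Drl} converges and is bounded by $8e^{3k}\Lambda^{-l}$. So the product over $l>J_k$ converges and has no zeros there. Hence $Z$ has at most $J_k^2\eta_k(E_k+1)\leq2^{-k}E_k$ zeros in $Y_k$.

By (F3) and (F4), for every $\beta$ and all $k\geq\beta+1$,
\[
N_\beta(E_k)\leq2^{-k}E_k+C_\beta,
\]
where $C_\beta$ accounts for the four fixed points. This proves the theorem.\qed

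\section{Further discussions}\label{s:further}

Theorem \ref{t:sparse} gives sublinear growth along a sequence, which is enough to refute \eqref{e:JT} with $\sigma=1$. We do not know whether $N_\beta(E)=o(E)$ can hold as $E\to\infty$, for every $\beta$, for a flow with a closed orbit.

The construction uses a totally disconnected horseshoe and a time change that is only $C^\infty$. It leaves the linear lower bound open for Anosov flows and for real analytic flows.

The exponent in Theorem \ref{t:upper}(1) is attained by geodesic flows on closed hyperbolic manifolds. It is not attained by every flow, as suspensions with constant roof show \cite[\S6.4]{JT}. We do not prove a matching lower bound for generic flows.

\end{document}
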